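\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conj}{Conjecture}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{On the first degree in which a conjecture of Harris fails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 14C22, 14C30, 14J70}
\keywords{Harris conjecture, Noether-Lefschetz locus, Hodge locus, period map}

\begin{abstract}
A component of the Noether-Lefschetz locus of degree $d$ surfaces in $\PP^3$ is special if its codimension is less than the geometric genus. Harris conjectured that each degree has finitely many special components. This was known for $d\le 6$, and Voisin found counterexamples of large degree. We prove that the conjecture is true for every $d\le 59$ and false for $d=60$.
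\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $S=\bigoplus S_n$ be the polynomial ring in four variables, and let $U_d\subset S_d$ be the set of forms $F$ defining a smooth surface $X_F\subset\PP^3$. For $d\ge4$, the forms for which $X_F$ has Picard number at least $2$ fill a countable union of proper subvarieties of $U_d$, the \emph{Noether-Lefschetz locus} $\NL_d$. We always give its irreducible components the reduced structure. Their codimension is at most $\binom{d-1}{3}$, and those of exactly this codimension are dense \cite{CHM}. The others are called \emph{special}.

\begin{conj}[Harris, see \cite{Green}]
For each $d\ge5$, the locus $\NL_d$ has finitely many special components.
\end{conj}

The case $d=5$ follows from the classification of the largest components by Green and Voisin \cite{Green,V89}. For $d=6,7$, Voisin \cite{V90} proved finiteness for the components whose natural scheme structure is reduced, and Adhihetty \cite{Adh} recently settled $d=6$ in full. On the other hand, Voisin \cite{V91} disproved the conjecture for large $d$ divisible by $4$. Dan \cite{Dan} showed that it fails for all $d\ge6$ if different scheme structures on one subvariety are counted separately. Movasati \cite{Mov1,Mov2} proposed a possible counterexample to the original statement in degree $8$. In arbitrary degree, Baldi, Klingler and Ullmo \cite{BKU} proved that the special components are not Zariski dense.

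Dan \cite{Dan} asked for the largest $d'$ such that the conjecture holds in all degrees $d\le d'$. We show that $d'=59$.

\begin{thm}\label{main}
The locus $\NL_d$ has finitely many special components for $5\le d\le 59$, and infinitely many for $d=60$.
\end{thm}

In particular, the octic loci of \cite{Mov1,Mov2} cannot yield infinitely many special components. The situation is now as follows.
\[
\begin{tabular}{|c|c|c|}
\hline
degree & special components & reference\\
\hline
$5$ & finitely many & \cite{Green,V89}\\
$6$ & finitely many & \cite{Adh}\\
$7\le d\le 59$ & finitely many & Theorem \ref{main}\\
$60$ & infinitely many & Theorem \ref{main}\\
$d\gg0$, $4\mid d$ & infinitely many & \cite{V91}\\
\hline
\end{tabular}
\]

The example in degree $60$ is a weighted version of Voisin's construction: she pulls back quartic surfaces, and we pull back elliptic surfaces. Nearly all the work goes into finiteness. As in \cite{BKU}, the Ax-Schanuel theorem converts infinitely many components into a variation of Hodge structure $W$ on a subvariety of $U_d$. We then show that the period map of $W$ has fibers of dimension greater than $d^2$. This step starts from a Hodge-theoretic form of Tyurin's observation \cite{Tyu} that restriction of sheaves to an anticanonical surface has isotropic image. Next we embed the tangent space of a fiber in the space of sections of a sheaf of degree at most $d$ on $\PP^3$. For $d\le59$, such a sheaf has enough sections only if the surfaces lift to a double solid or to an elliptic fibration. These two cases are excluded by counting parameters.

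\section{Proof of main theorem}

Put $s(n)=\binom{n+3}{3}$ for $n\ge0$ and $s(n)=0$ for $n<0$. Since $s(d)-\binom{d-1}{3}=2d^2+2$, a component $Y\subset U_d$ is special exactly when
\begin{equation}\label{special}
\dim Y\ge 2d^2+3 .
\end{equation}
In \S\S\ref{secW}--\ref{secdouble} we assume that $5\le d\le59$ and that $\NL_d$ has infinitely many special components.

Parameter spaces are shrunk, and replaced by generically finite covers, without change of notation. In this way a construction, or a morphism of Hodge structures, that exists at a very general point is spread out over the family. A differential form is \emph{holomorphic} if it is regular on a smooth projective model, and a variety is \emph{regular} if it has no holomorphic $1$-form. We use the following standard facts. Holomorphy can be tested after a dominant pull-back. Traces of holomorphic (resp. logarithmic) forms are holomorphic (resp. logarithmic). The kernel of a holomorphic form contains every covering family of rationally connected subvarieties. A closed form descends along a fibration whose fibers are connected and lie in its kernel.

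\subsection{A variation of Hodge structure}\label{secW}
We write $\theta$ for the differential of a period map.

\begin{lem}\label{lemW}
There exist an irreducible $\GL_4$-invariant variety $Z\subset U_d$ whose very general member has Picard number $1$, a subvariation $W$ of the primitive rational cohomology which is irreducible at a very general point, and a connected normal $\mathbb{Q}$-subgroup $\mathbf G$ of its algebraic monodromy group, with the following property. For a Zariski dense set of special components $Y\subsetneq Z$ there is a Hodge class $0\ne\gamma\in W$ over $Y$ such that
\begin{enumerate}
\item the connected monodromy group of $W$ over $Y$ lies in $\mathbf G$;
\item $\mathfrak g\gamma\subset F^1W+\theta(TZ)\gamma$ at a general point of $Y$, where $\mathfrak g=\operatorname{Lie}\mathbf G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be a component of the closure of the union of the special components which contains infinitely many of them. These are dense in $Z$, and $Z\not\subset\NL_d$. Decompose the primitive cohomology into irreducible factors. One factor $W$ has a nonzero Hodge class $\gamma$ over a dense set of the $Y$.

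Let $\mc Z\subset F^1W$ be a component, dominating $Z$, of the Zariski closure of the points $(F,c\gamma)$ with $F\in Y$ and $c\in\CC$. On an open subset of $\mc Z$, the tangent vectors that are horizontal for the Gauss-Manin connection form a foliation. The lifts of the $Y$ are tangent to it. Let $\mc L$ be the leaf through a very general point, $\gamma$ its flat class, $\mc B$ its Zariski closure, and $\mathbf G$ the connected monodromy group over $\mc B$. By \cite{Andre}, $\mathbf G$ is semisimple and normal in the generic Mumford-Tate group.

The Ax-Schanuel theorem \cite[Theorem A]{BCFN} says that an algebraic subvariety of the flat principal $\mathbf G$-bundle over $\mc B$ which contains a horizontal lift of $\mc L$ has dimension at least $\dim\mc L+\dim\mathbf G$. Apply it to the frames that carry $\gamma$ to the tautological class. We get $\dim\mc B-\dim\mc L\ge\dim\mathbf G\gamma$. Hence the local flat projection $\mc B\to\mathbf G\gamma$ is a submersion at general points of $\mc L$, which gives the inclusion (2) there. The ideal complementary to $\mathfrak g$ in the monodromy Lie algebra is a constant variation on $\mc B$, so the differential of its period map vanishes on $T\mc L$.

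These two conditions are constructible, and there are finitely many possible $\mathbf G$. So for one $\mathbf G$ they hold on a dense open subset of $\mc Z$. This gives (1) and (2).
\end{proof}

From now on $F\in Z$ is very general and $X=X_F$. Thus $S/(F)$ is factorial and $W^{2,0}\neq0$. Let $Z'$ be the component through $F$ of the fiber of the period map of $W$. It is $\GL_4$-invariant, and algebraic by \cite{BBT}. For a linear form $\ell$, put
\[T:=T_FZ'\subset S_d,\qquad \tau:=\dim (T\cap \ell S_{d-1}).\]
A variety \emph{carries} $W$ if $W$ embeds in the second cohomology of a smooth projective model. Since $W$ is irreducible, a morphism of Hodge structures is injective on $W$ once it is nonzero on one form in $W^{2,0}$. If the members of a family carry the same $W$, then these forms extend to holomorphic forms on the total space, by the theorem of the fixed part \cite{Del}.

\subsection{Restriction to an anticanonical divisor}
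A \emph{$k$-extension} of a form $F_0$ is a weighted homogeneous polynomial
\[\Psi(x,t)=F_0+u_1t+u_2t^2+\cdots\neq F_0,\qquad \deg t=k .\]
Recall that the monodromy of the plane sections $C$ of a smooth surface in $\PP^3$ is Zariski dense in the symplectic group of $H^1(C)$ \cite[4.4.1]{Weil}. So a very general plane section has simple Jacobian.

\begin{lem}\label{regular}
Let $F_0$ define a smooth plane curve $C$ of degree $d$ with simple Jacobian. If $k\ge2$ and $\Psi$ is a $k$-extension of $F_0$, then the surface $\Psi=0$ is regular.
\end{lem}

\begin{proof}
The curve $C=\{t=0\}$ is nef and big and lies in the smooth locus. So $H^1$ of a resolution injects into $H^1(C)$, and is either zero or all of $H^1(C)$. In the second case the curves $\Psi(x,\epsilon p)=0$ are isomorphic to $C$ for all $p$ of degree $k$ and small $\epsilon$, by the Torelli theorem. They are then projectively equivalent. If $u_j$ is the first nonzero coefficient, all $u_jp^j$ therefore lie in the Jacobian ideal of $F_0$. By Macaulay duality so does $u_j$. This is impossible, since $\deg u_j<d-1$.
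\end{proof}

Put $D(k):=d^2+2(k-3)(d-k)+2$.

\begin{prop}\label{antican}
\begin{enumerate}
\item The space $T$ contains a nonzero multiple of every quartic form.
\item Let $H$ be a plane and $k\ge3$. Suppose that, for very general $F\in Z$, the form $F|_H$ has a $k$-extension $\Psi$ whose zero locus carries $W$. Then $k\le d/2$ and $\tau\ge D(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both parts together, using a family of surfaces $X_z$, $z\in Z_1$, in a threefold $\mathbb T$ with an anticanonical divisor $Q$.

For (1), take $\mathbb T=\PP^3$, a very general quartic $Q$, $Z_1=Z$, and $C_1=X_z\cap Q$. For (2), let $\mathbb T$ be the $\PP^1$-bundle compactifying $\mo_H(k)$. Let $Q$ be the union of $t=0$, $t=\infty$ and $x_0x_1x_2=0$, in general coordinates on $H$. Let $Z_1$ parametrize all surfaces $\Psi(x,\lambda t+p)=0$ with $\lambda\in\CC^*$ and $\deg p=k$, and let $C_1$ be the curve $t=0$.

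Choose $Y$ as in Lemma \ref{lemW} meeting the open sets used below, and let $Y_1\subset Z_1$ lie over $Y$. At a very general point of $Y_1$, the Jacobian of $C_1$ is simple, since this is so for $p=0$, and $X_z$ is regular. Put $N=h^0(Q,\mo(X_z))$.

\emph{Claim.} The variety $Y_1$ is fibered over a base of dimension at most $N$, in such a way that $W$ and the restriction to $Q$ of the equation of $X_z$ are constant on the fibers.

\emph{Step 1: a closed $1$-form.} Choose a simultaneous resolution $\pi:\wt X\to X_z$ on which $\pi^{-1}Q$ has simple normal crossings. Since the coordinates are general, we may take $\pi$ finite near the double curves of $Q$. Let $C$ be the union of the components of $\pi^{-1}Q$ that are not contracted, and $\overline C=(X_z\cap Q)_{\rm red}$. Let $\sigma$ be the $3$-form on $\mathbb T$ with simple poles along $Q$. Contracting $\pi^*\sigma$ with $g\in TZ_1$ gives a logarithmic $2$-form $\omega_g$ on $\wt X$. It has no pole on a contracted component, because such a component lies over a smooth point of $Q$. Since $\sigma$ is closed, the classes of these forms in $H^2(\wt X\setminus C)$ satisfy
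\begin{equation}\label{closed}
\nabla_c\,\omega_g-\nabla_g\,\omega_c=\omega_{[c,g]}.
\end{equation}
The residue of $\omega_g$ is the pull-back, with the multiplicities of $\pi^*Q$, of the contraction of $\Res\sigma$ with the normal displacement of $\overline C$.

Let $V\subset H^2(\wt X\setminus C)$ consist of the classes whose residue is pulled back in this way from the smooth locus of $\overline C$. It is a mixed Hodge structure containing $W$ and every $\omega_g$. Let $Z_Q\subset Z_1$ denote a fiber of the map that restricts the equation to $Q$. The quotient $\Res V$ is constant on $Z_Q$. The trace embeds $\Res F^2V$ in $H^0(\omega_{X_z\cap Q})$. This space has dimension $N-1$, as $\omega_Q$ is trivial and $H^1(\mo_Q)=0$.

\emph{Step 2: the fibration.} A multiple of $\gamma$ is the class of a line bundle of degree $0$ on each component of $C$. Its restriction to $C$ defines a point of the semi-abelian quotient $J$ of $\operatorname{Pic}^0C$ with cotangent space $\Res F^2V$. This point is given by integration over a lift $\wt\gamma\in H_2(\wt X\setminus C)$ of $\gamma$; see \cite{Car}. Let $\Lambda$ be a general fiber of the algebraic map on $Y_1$ that records the equation on $Q$ and this point.

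Let $c$ be a vector field tangent to the fibers $Z_Q$, and $g$ a vector field that descends to their base. Then $\omega_c$ and $\omega_{[c,g]}$ are holomorphic, and $\Res\omega_g$ is constant on $Z_Q$. At points of $Y_1$, equation \eqref{closed} gives
\begin{equation}\label{sym}
\partial_c\int_{\wt\gamma}\omega_g=\partial_g\int_\gamma\omega_c .
\end{equation}
The right side vanishes if $g$ is tangent to $Y_1$. The residues of these $\omega_g$ span a space whose dimension $r$ is that of the family of curves $X_z\cap Q$, $z\in Y_1$. So the map $Y_1\cap Z_Q\to J$ has rank at most $N-1-r$. Allowing for the scalar in the equation, $\Lambda$ has codimension at most $N$.

\emph{Step 3: $W$ is constant on $\Lambda$.} If $c$ is tangent to $\Lambda$, the left side of \eqref{sym} vanishes for all $g$. By Lemma \ref{lemW}(2), $\omega_c$ is orthogonal to $U:=\mathfrak g\gamma$, which is a variation of Hodge structure on $Y_1$. Let $V_U$ be the quotient of $V$ by the image of $U^\perp\subset H^2(\wt X)$. For a vector field $g$ on $Y_1$ that descends to the base of the fibers $\Lambda$, equation \eqref{closed} shows that $\omega_g$ is a global flat section of $V_U$ over $\Lambda$.

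We can choose $g$ so that $\Res\omega_g$ is nonzero and supported on $C_1$. In (1) take any $g$ that moves $C_1$. In (2) take a general translation $t\mapsto t+\epsilon p$ with $x_0x_1x_2\mid p$. The monodromy invariants of $V_U$ form a mixed Hodge substructure \cite{SZ}. As $H^1(C_1)$ is simple, their residues contain $H^1(C_1)(-1)$. Let $U'$ be the orthogonal complement of the invariants in $U$. Then the extension of $H^1(C_1)(-1)$ by $U'$ induced by $H^2(\wt X\setminus C_1)$ splits.

Suppose $U'\ne0$. Since a variation of type $(1,1)$ has finite monodromy, $U'$ contains a holomorphic form $\omega\ne0$. The curve $C_1$ is very general in its linear system on $\wt X$, so the splitting spreads out over a cover $\mc B$ of an open part of that system. It says that the pull-back of $\omega$ to the universal curve has zero component in $H^1(\mc B,H^1(C_1))$. Hence this pull-back comes from $\mc B$. That is absurd, since the curves sweep out $\wt X$.

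So the connected monodromy group of $\Lambda$, a reductive subgroup of $\mathbf G$, fixes $\gamma$ and the tangent space $\mathfrak g\gamma$. It therefore fixes the orbit $\mathbf G\gamma$ pointwise. The connected kernel of the action of $\mathbf G$ on this orbit is normal in the generic Mumford-Tate group and has nonzero invariants. It is trivial because $W$ is irreducible. This proves the claim.

\emph{Step 4: conclusion.} In (1) we have $N=2d^2+2$, so $\dim\Lambda>0$ by \eqref{special}. The assertion follows from the density of the $Y$ and semicontinuity.

In (2), let $m$ be the degree of $\Psi$ in $t$. The surface is not rational, so $m\ge2$ and $k\le d/2$. Counting the monomials on the boundary of the Newton polytope and using $k\ge3$,
\begin{align*}
N&=\tbinom{d+2}{2}+\tbinom{d-mk+2}{2}+3\sum_{0<j<m}(d-jk)\\
&\le\tbinom{d+2}{2}+\tbinom{d-2k+2}{2}+3(d-k)=2d^2+4-D(k).
\end{align*}
The pair formed by the equation of $C_1$ and the period of $W$ is constant on $\Lambda$. It is also invariant under rescaling $t$, which changes the equation on $Q$. So this pair depends on at most $N-1$ parameters. Hence $\dim Y\le\tau+N-1$, and \eqref{special} gives $\tau\ge D(k)$.
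\end{proof}

\subsection{Degeneration along planes}\label{secdeg}
Let $\mc X\subset\PP^3\times Z'$ be the universal surface. Extend a nonzero form in $W^{2,0}$ to a holomorphic form $\omega$ on $\mc X$. Its kernel contains the $\GL_4$-orbits. Fix a point $\xi\in\PP^3\setminus X$. The trace of $\omega$ under the projection $\mc X\to\PP^2\times Z'$ from $\xi$ comes from $Z'$. After subtracting a form on $Z'$, we assume that this trace is zero. We view $g\in T$ as the tangent vector $(0,g)$ of $\PP^3\times Z'$.

\begin{lem}\label{descent}
Let $H=\{\ell=0\}$ be a plane through $\xi$. Every $g\in T$ divisible by $\ell$ lies in the kernel of $\omega$ at the points of $C=X\cap H$.
\end{lem}

\begin{proof}
The monodromy of the plane sections of $X$ acts trivially on $W$. As $F$ is very general, it follows that $H^1(C)\otimes W$ is an irreducible Hodge structure. It has a nonzero $(3,0)$-part. So $W$ has no nonzero morphism to $H^1(C)\otimes H^1(\overline\Lambda)$, where $\overline\Lambda$ is a smooth projective model of the fiber of $Z'\to S_d/(\ell)$ through $F$. Hence $\omega$ has no mixed component on $C\times\overline\Lambda$.

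On the family $\mc C\subset\mc X$ of sections by $H$, the covector $\iota_g\omega$ thus vanishes on $TC$. It is then pulled back from $Z'$ and constant along $C$. Its trace is zero, so it is zero. Finally, $T\mc C$ and the orbits span $T\mc X$.
\end{proof}

We shall use the following construction twice. Let $p=\ell_1\cdots\ell_k$ be a product of distinct linear forms, and let $F_s$ be a curve of forms that are all congruent modulo $p$. Fix a graded complement of the ideal $(p)$ and expand $F_s=\sum u_j(s)p^j$ with coefficients in it. Then $u_0$ is constant, and some $u_j$ has a pole at a point at infinity of the curve. After a base change there is a function $\epsilon$ vanishing at that point such that the $\epsilon^ju_j$, $j\ge1$, have finite limits, not all zero. The equations
\begin{equation}\label{limit}
p=\epsilon t,\qquad \sum \epsilon^ju_j(s)\,t^j=0
\end{equation}
define the surface $F_s=0$ when $\epsilon\ne0$. For $\epsilon=0$ they define a $k$-extension of $F_s|_H$ over at least one plane $H=\{\ell_i=0\}$. The family contains the constant curve $\ell_i=t=0$ and is smooth at its general point.

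\begin{prop}\label{large}
Let $k$ be the largest integer such that $T$ contains a nonzero form vanishing on $k$ general planes through $\xi$. Then $4\le k\le d/2$ and
\[\tau\ge D(k)\ge d^2+2d-6 .\]
In particular $d\ge8$.
\end{prop}

\begin{proof}
Proposition \ref{antican}(1) gives $k\ge4$. The map $Z'\to S_d/(p)$ has positive-dimensional fibers. Apply \eqref{limit} to a curve in its generic fiber. We obtain a family of surfaces $\Psi=0$ over a plane $H$, and $\omega$ restricts to a holomorphic form on its total space.

By Lemma \ref{descent}, $\omega|_{\mc C}$ descends to the family of plane curves $F|_H=0$, so it is unchanged in the limit. Its contraction with $TC$ is nonzero, because $T\mc C$ and the orbits span $T\mc X$. If $\omega$ vanished on the surface $\Psi=0$, contraction with a parameter direction would therefore give a nonzero holomorphic $1$-form on that surface. This contradicts Lemma \ref{regular}. So the surface carries $W$, and Proposition \ref{antican}(2) applies.
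\end{proof}

\subsection{A sheaf of degree at most $d$}
On a line $L$ through $\xi$, choose an affine coordinate $t$ with its pole at $\xi$. Let $t_1,\dots,t_d$ be the points of $X\cap L$, and let $\omega_i$ be the corresponding local branches of $\omega$ on $\PP^2\times Z'$. Since $\sum\omega_i=0$, the trace
\[\eta:=\sum_i\omega_i\wedge d\log(t-t_i)\]
is independent of the coordinate. It is a closed logarithmic $3$-form. On $\PP^3\times Z'$ its only pole is $\mc X$, with residue $\omega$. Its kernel contains the orbits of the stabilizer of $\xi$ in $\GL_4$. The formula also shows:
\begin{equation}\label{kernel}
\text{if $g|_L=0$ and $g\in\ker\omega$ on $X\cap L$, then $g\in\ker\eta$ along $L$.}
\end{equation}

Let $\varphi:\PP^3\times Z'\dashrightarrow\mc M$ define the algebraic part of the foliation $\ker\eta$ (see \cite[Definition 2.4]{AD}). Its fibers are connected and tangent to $\ker\eta$, and it contracts every covering family of subvarieties tangent to $\ker\eta$. The form $\eta$ descends to $\mc M$. For general $x\in\PP^3$ put
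\[T(x):=\{g\in T\mid g(x)=0,\ d\varphi_{(x,F)}(g)=0\}.\]
Let $E$ be the torsion-free quotient of $T\otimes\mo_{\PP^3}$ with general fiber $T/T(x)$. Evaluation $T\otimes\mo\to\mo(d)$ factors through $E$, so $T\subset H^0(E)$. By the \emph{slopes} of a torsion-free sheaf we mean the degrees of its summands on a general line. The slopes of $E$ are nonnegative.

\begin{prop}\label{sheaf}
The sheaf $E$ has degree at most $d$ and at least four positive slopes. If $g\in T$ vanishes as a polynomial on a general plane through $\xi$, then it vanishes there as a section of $E$.
\end{prop}

\begin{proof}
The last assertion follows from Lemma \ref{descent} and \eqref{kernel}, because the fibers of $Z'\to S_d/(\ell)$ are algebraic. The elements $\ell\,\partial_iF$ with $\ell(\xi)=0$ define a map $\mo(1)^4\to E^{\vee\vee}$. It is injective: $\eta|_{\PP^3}\neq0$, so $\varphi$ is generically finite on $\PP^3$, and the Euler field does not kill $F$. This gives four positive slopes.

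Choose $\mc M$ smooth and projective, such that the polar divisor $\Delta$ of $\eta$ has simple normal crossings and no divisor of $\PP^3\times Z'$ is mapped into codimension $2$. A divisor mapping onto a component of $\Delta$ is a pole of $\eta$, so it is $\mc X$.

We claim that $K_{\mc M}+\Delta$ is pseudo-effective. Suppose not. Consider covering families of positive-dimensional subvarieties of $\mc M$ having a log resolution $(V,\Delta_V)$, with $\Delta_V$ containing the preimage of $\Delta$, for which $K_V+\Delta_V$ is not pseudo-effective. Choose one with $\dim V$ minimal, and a movable class negative on $K_V+\Delta_V$. By \cite[Theorem 1.4 and its proof]{CP}, the maximal destabilizing subsheaf of $T_V(-\log\Delta_V)$ defines an algebraic foliation whose leaves are again of this kind. By minimality, $T_V(-\log\Delta_V)$ is semistable of positive slope. So $(V,\Delta_V)$ has no logarithmic forms of positive degree. The family is then tangent to $\ker\eta$, contrary to the choice of $\mc M$.

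On a general line $L$ we therefore have $\deg\varphi^*T_{\mc M}(-\log\Delta)|_L\le0$. The map $g\mapsto(g/F,d\varphi(g))$ identifies $E|_L$ generically with $\mo_L\oplus\varphi^*T_{\mc M}(-\log\Delta)|_L$. Indeed, $\varphi$ is invariant under the stabilizer of $\xi$, which is transitive on $\PP^3\setminus\xi$, and $F$ maps to $(1,0)$. This map is regular on those local sections of $T\otimes\mo_L$ whose evaluation vanishes on $X\cap L$. They form a subsheaf of colength $d$. Hence $\deg E\le d$.
\end{proof}

\subsection{Interpolation at general points}
Let $\mc G$ be a torsion-free sheaf on $\PP^3$ and $V\subset H^0(\mc G)$. The \emph{rank} of $V$ is the rank of the subsheaf it generates. For a general finite set $\Xi$, let $V(\Xi)$ be the space of sections in $V$ vanishing on $\Xi$. Let $N_r$ be the least size of a general $\Xi$ for which $V(\Xi)$ has rank less than $r$. Then $N_1\ge N_2\ge\cdots$ and $\dim V=\sum N_r$. Put
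\[\phi_k(a):=s(a)-s(a-k-1),\qquad \psi_k(a):=s(a-1)-s(a-k-1).\]

\begin{lem}\label{interp}
Suppose that $\mc G$ has slopes $d_1\ge d_2\ge\dots\ge0$, and in (4) and (5) that $\deg\mc G\le d$.
\begin{enumerate}
\item We have $\dim V\le\sum s(d_i)$. If no nonzero element of $V$ vanishes on $k+1$ general planes through $\xi$, then $\dim V\le\sum\phi_k(d_i)$, and the elements vanishing on one such plane form a space of dimension at most $\sum\psi_k(d_i)$.
\item A subspace of $V$ of rank $r$ has dimension at most $N_1+\dots+N_r$.
\item If $d_r\ge d_{r+1}+2$, then $\mc G$ has a saturated subsheaf with slopes $d_1,\dots,d_r$, and $N_{r+1}\le s(d_{r+1})$. In any case $N_1\le s(d_1)$.
\item If $\mu$ is an integer with $4\mu-2>d$, then $\mc G$ has a saturated subsheaf of some rank $r\ge0$ and degree at least $r\mu$ whose quotient has all slopes at most $\mu$.
\item Suppose $r\le2$ and $N_r>N_{r+1}+d+1$, and let $|\Xi|=N_{r+1}$. The saturation $\mc G_r$ of the sheaf generated by $V(\Xi)$ is independent of $\Xi$. The space $V_r=V\cap H^0(\mc G_r)$ has the numbers $N_1,\dots,N_r$. The sheaves generated by $V_r$ and by $V(\Xi)$ have the same degree.
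\end{enumerate}
\end{lem}

\begin{proof}
(1) Sections vanishing on $j$ planes restrict to sections of $\mc G^{\vee\vee}(-j)$ on the next plane. Successive restriction to lines bounds the latter by $\sum_{d_i\ge j}\binom{d_i-j+2}{2}$. Now sum over $j$.

(2) The numbers $N_i$ of a subspace are at most those of $V$.

(3) The subsheaf is given by the Grauert-M\"ulich theorem \cite[Chapter 3]{HL}. A section of the quotient vanishing to order $d_{r+1}+1$ at a general point vanishes on the general lines through that point, so it is zero. This fat point is a limit of $s(d_{r+1})$ distinct points, and semicontinuity gives the bound. The same argument works for $r=0$.

(4) If $d_1\le\mu$, take $r=0$. Otherwise cut at the first gap of size at least $2$ following the last slope greater than $\mu$; if there is none, take $\mc G$. If the subsheaf has a slope less than $\mu$, it has the slopes $\mu+1,\mu,\mu-1$. A fourth slope would force $d\ge4\mu-2$.

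(5) The saturation is unchanged when a general point is added to $\Xi$, hence also when one point is exchanged for another. This proves the first two statements. For the third, let $V'=V_r(\Xi')$ with $|\Xi'|<|\Xi|$, so that $N_r(V')>d+2$. Suppose that for general $x$ the space $V'(x)$ fails to generate the same sheaf as $V'$ along a surface $D_x$. For $y\in D_x$, the evaluations at $x$ and $y$ are then dependent. If $D_x$ is independent of $x$, then $V'(y)$ has codimension $r$ and rank less than $r$, so $N_r(V')\le r$ by (2). If $D_x$ moves, then $d+1$ general points force all $r\times r$ determinants to vanish on $d+1$ surfaces, so $N_r(V')\le d+1$. Both are impossible.
\end{proof}

From now on the $N_r$ refer to $T\subset H^0(E)$. The space $T(\Xi)$ is the tangent space of an algebraic subvariety of $Z'$, namely a fiber of $F\mapsto(F(x),\varphi(x,F))_{x\in\Xi}$.

\subsection{Subfamilies of rank one and two}

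\begin{lem}\label{rankone}
Let $\Sigma$ be an irreducible family of forms, or of pairs of forms, $F_s$. Suppose that its general tangent space is $P\cdot u$, where $P$ is a linear system of degree $e\ge1$ without fixed part. Then a general member has a $k$-extension $\Psi$ with $k\ge e$ and $u_1\neq0$, and $F_s=\Psi(x,p_s)$ with $p_s\in S_k$. For general $x$, the general fibers of $s\mapsto p_s(x)$ are the components of the fibers of $s\mapsto F_s(x)$.
\end{lem}

\begin{proof}
We may take $\Sigma$ smooth and affine. Over $K=\CC(\PP^3)$, the map $s\mapsto F_s(x)$ factors through a smooth affine curve, finite over the closure of its image, with connected general fibers. If this curve had positive genus, its Jacobian would be a quotient of the Albanese variety of $\Sigma$. If it had two points at infinity and genus $0$, it would have a nonconstant unit, proportional to a unit of $\Sigma$. In both cases the fibers would be defined over $\CC$. But their tangent spaces $\{p\in P\mid p(x)=0\}$ depend on $x$. So the curve is the affine line.

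Let $p$ be its coordinate, normalized to vanish at a general $s_0$. After multiplying by a rational function of $x$, we may assume that $p\in\CC[\Sigma]\otimes S_k$ for some $k$ and that no prime $q\in S$ divides $p$. Write $F_s=\sum u_jp^j$ with $u_j$ rational in $x$. Modulo any $q$, the function $p$ is nonzero and vanishes at $s_0$, so it is transcendental over the residue field of $q$. Hence no $u_j$ has a pole along $q$. The tangent space at $s_0$ lies in $S_k\cdot u_1$, so $u_1\ne0$ and $k\ge e$.
\end{proof}

\begin{prop}\label{ranktwo}
Suppose that $N_2>N_3+d+1$. Let $c$ be the degree of the rank two sheaf generated by $T(\Xi)$, where $|\Xi|=N_3$. Then $c\le5d/6$. If $c>7d/10$, then
\[\dim Z\le N_1+N_2+s(d-c)+20(d-c)+2d .\]
\end{prop}

\begin{proof}
Let $\Sigma\subset Z'$ have tangent space $V=T(\Xi)$. Note that $\Xi\neq\emptyset$, and that $V(x)$ still has rank $2$ for general $x$. The map $(x,F)\mapsto(x,F(x),\varphi(x,F))$ on $\PP^3\times\Sigma$ factors, with connected fibers, through a fibration $\mc P\to\PP^3$ in surfaces. The value $F(x)$ defines a rational section $\Phi$ of $\mo(d)$ on $\mc P$. On a suitable model, the universal surface over $\Sigma$ dominates a prime divisor $\Gamma\subset\mc P$. As $\eta$ descends to $\mc P$, the form $\omega$ descends to $\Gamma$.

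Let $\mc S$ be a smooth projective model of the geometric generic fiber, and let $\Delta$ be the reduced sum of the other zeros and poles of $\Phi$ on it. We take $\Gamma$ smooth on $\mc S$, and $\Gamma+\Delta$ with simple normal crossings. All of this is done simultaneously for the subvarieties $\Sigma$ that fiber $Z'$.

\emph{Step 1: $\mc S$ is regular.} Otherwise its Albanese variety is a nonzero quotient of that of $\Sigma$. This gives a nonzero linear form on $V$ vanishing on every $V(x)$. Its kernel has rank at most $1$ and contains $V(x)$, a contradiction.

\emph{Step 2: the components of $\Gamma$ on $\mc S$ have positive genus.} They are Galois conjugate, so suppose that all are rational. They then lie in $\ker\omega$. Thus at a general $x\in X$, every $g\in V$ with $g(x)=0$ lies in $\ker\omega$. Now $\alpha(g):=(g,F\iota_g\eta)$ is a tuple of forms of degree at most $d$, and $F\eta=dF\wedge\omega$ on $\mc X$. So $g\mapsto\alpha(g)(x)$ has rank one for $x\in X$. As $S/(F)$ is factorial, we can write
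\[\alpha(g)=p(g)\,v+F\,\vartheta(g),\]
where $v$ is a fixed tuple, $p(g)$ is a form, $\vartheta(g)$ is constant, and $p,\vartheta$ are linear in $g$. All $\alpha(g)$ vanish at a point $x_0\in\Xi$. Hence $\vartheta=0$ on the subspace $V_0=\{p(g)(x_0)=0\}$, of codimension at most $1$. For general $x\in\PP^3$, the space $V_0\cap\{g(x)=0\}$ therefore lies in $\ker\eta$.

The whole hyperplane $V\cap\{g(x)=0\}$ does not lie in $\ker\eta$, since it is tangent to an algebraic subvariety and is larger than $V(x)$. So it meets $\ker\eta$ exactly in $V(x)$. It follows that $V(x)=V_0\cap\{g(x)=0\}$. Then $V_0$ has rank $1$ and contains $V(x)$, a contradiction.

\emph{Step 3: if $0<\rho<1$ and $K_{\mc S}+\Delta+\rho\Gamma$ is pseudo-effective, then $c\le\rho d$.} Let $\mc P_L\to L$ be a log smooth model over a general line. Choose it so that every divisor $\{x\}\times\Sigma$ maps onto a divisor; only finitely many $x$ require blowing up. A general member of $\Sigma$ then defines a section that misses $\Delta$, meets $\Gamma$ in $d$ points, and has normal bundle of degree at least $c$. These sections cover $\mc P_L$. By abundance for surfaces and weak positivity for log canonical pairs \cite{Fuj}, the divisor $K_{\mc P_L/L}+\Delta+\rho\Gamma$ is pseudo-effective. Intersecting it with a section gives $c\le\rho d$.

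\emph{Step 4: the minimal model program.} Let $\rho\in\{7/10,5/6\}$ and suppose that $K_{\mc S}+\Delta+\rho\Gamma$ is not pseudo-effective. Then $\mc S$ is rational by Step 1. Run the minimal model program for this divisor. No component of $\Gamma$ is contracted, and some component of $\Delta$ survives, because $\Phi$ must have a pole. The result is not a $\PP^1$-fibration, since a fiber would have degree at least $-2+1+2\rho>0$. So it is a dlt log del Pezzo surface of Picard number one. On it $K+\Gamma$ is effective, by Step 2. A component $\Delta_0$ of $\Delta$ thus satisfies
\[(K+\Delta+\rho\Gamma)\cdot\Delta_0<0<\Delta\cdot\Delta_0\le(K+\Delta+\Gamma)\cdot\Delta_0 .\]
In particular $\Delta_0\cong\PP^1$. We apply adjunction \cite[Chapters 3 and 4]{Kol}. At a point of $\Gamma\cap\Delta_0$ of index $m$, the local intersection number is $a/m$ with $a$ an integer, and the different is $1-1/m+\rho a/m\le1$. Hence $a=1$. Let $m_1,\dots,m_r$ be the indices of these points. Let $\delta$ be the sum of the coefficients $1-1/m$, $2\le m\le\infty$, at the remaining points. Then
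\[\sum_{i=1}^r\Big(1-\frac{1-\rho}{m_i}\Big)+\delta<2<r+\delta .\]
For $\rho=5/6$ there is no solution, so $c\le5d/6$. For $\rho=7/10$, all $m_i$ equal $1$, and the remaining indices are $(2)$ with $r=2$, or $(2,3)$ or $(2,4)$ with $r=1$. In each case $\Delta=\Delta_0$. If $m$ is the least common multiple of the indices, then $(K+\Delta+\Gamma)\cdot\Delta=1/m$, while $\Delta^2$ is a positive multiple of $1/m$. So $K+\Gamma$ is numerically trivial. Hence $h^0(K_{\mc S}+\Gamma)=1$, and $\Gamma$ is an irreducible curve of genus one on $\mc S$.

\emph{Step 5: the count.} Let $c>7d/10$. The Jacobian of $\Gamma\to\PP^3$ has a minimal Weierstrass model $\mc E$, with coefficients $(A,B)\in S_{4\chi}\times S_{6\chi}$. As $\mc S$ is rational, the direct image of $\omega_{\mc P_L/L}(\Gamma)$ equals that of $\omega_{\Gamma_L/L}$, which is $\mo(\chi)$. Intersecting with a section as in Step 3 gives $\chi\le d-c$. A multisection maps $\Gamma$ to $\mc E$. Up to a form on $Z'$, the form $\omega$ is the pull-back of a holomorphic form $\omega'$ on the family of the $\mc E$.

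Now let $L$ be a general line through $\xi$, let $x\in L$ be general, and let $L'$ be a general line through $x$. The elliptic surface $\mc E_{L'}$ carries $W$, and so it is regular. Consider the subvariety of $Z$ on which the following data are fixed: the restriction of $(A,B)$ to $L\cup L'$, the form $F|_L$, and the $d$ points of $\mc E_L$ over $X\cap L$. It has codimension at most $(20\chi+2)+(d+1)+d$, and it lies in $Z'$.

Let $g$ be tangent to it. The holomorphic $1$-form $\iota_g\omega'$ vanishes on $\mc E_{L'}$, hence on the fiber $\mc E_x$, hence on $\mc E_L$. So the covectors $\iota_g\omega_i$ on $Z'$ are all equal. Their sum is zero, so they vanish. Since the orbits lie in $\ker\omega$, we get $g\in\ker\omega$ on $X\cap L$. By \eqref{kernel}, $g\in T(x)$. Finally, Lemma \ref{interp} gives $\dim T(x)\le(N_1+N_2-2)+(s(d-c)-1)$. Adding the two bounds proves the proposition.
\end{proof}

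\subsection{Elliptic fibrations and double solids}\label{secdouble}

\begin{lem}\label{elliptic}
Consider a family of pairs $(A,B)\in S_{40}\times S_{60}$ such that each elliptic fibration $y^2=w^3+Aw+B$ over $\PP^3$ carries a very general member of the variation $W$. Then the family has dimension at most $231$.
\end{lem}

\begin{proof}
Write the pairs as $(q^4A,q^6B)$, where $(A,B)\in S_{4\chi}\times S_{6\chi}$ is minimal. The form $q$ accounts for $s(10-\chi)-1$ parameters. Let $Z_2$ be the family of minimal pairs, enlarged to be $\GL_4$-invariant. The elliptic surface over a general line carries $W$. Hence $\chi\ge2$, and the period image has dimension at most $10\chi-2$.

Let $Z_2'$ be a general fiber of the period map and $T_2$ its tangent space. Extend a nonzero form in $W^{2,0}$ to a holomorphic form on the total fibration over $\PP^3\times Z_2'$, odd under $y\mapsto-y$. Contracting with the vector field dual to $dw/y$ gives a nonzero $1$-form $\beta$ of weight $\chi$ on $\CC^4\times Z_2'$. It determines the $2$-form, and it is regular, as one sees along the zero section. If $\varpi_1,\varpi_2$ are the local periods of $dw/y$, then integration over cycles shows that both forms $\varpi_i\beta$ are closed. So $d\beta=-d\log\varpi_i\wedge\beta$ is decomposable, and the periods, hence $A$ and $B$, are constant along its kernel. The contraction of $d\beta$ with the Euler field is $\chi\beta\ne0$.

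The quotient of $T_2\otimes\mo$ by this kernel is therefore a sheaf of rank $2$ and degree at most $\chi$, and $T_2$ injects into its sections. By $\GL_4$-invariance it is generically a quotient of $\mo(1)^4$, so both slopes are positive. Thus
\[\dim Z_2\le s(\chi-1)+4+10\chi-2 .\]
For $2\le\chi\le8$ the total is at most $211$. For $\chi=9,10$ it suffices to show $\dim Z_2\le228$.

If the larger slope $a$ is at most $6$, then $\dim Z_2\le84+35+98=217$. Let $a\ge7$, and let $P\subset S_a$ be the part of $T_2$ lying in the subsheaf $\mo(a)$. The quotient has degree at most $3$. If $\dim P\le85$, then $\dim Z_2\le85+20+98$. So let $\dim P\ge86$.

Let $\Sigma\subset Z_2'$ be defined by fixing $(A,B)$ on five general lines. For $g$ tangent to $\Sigma$, the function $\beta(g)$ vanishes on these lines, since the elliptic surfaces over them are regular. So $T\Sigma$ consists of the sections vanishing on the five lines. No cubic contains five general lines. Hence $T\Sigma\subset P$ and $\dim T\Sigma\ge\dim P-50>s(4)$. By Lemma \ref{rankone}, $(A,B)$ has a $k$-extension $(A(x,t),B(x,t))$ with $k\ge5$.

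The form $\beta$ does not vanish on $T\Sigma$. Otherwise $\varpi_i\beta$ would be constant along $\Sigma$. The members of $\Sigma$ would then be of the form $(f^4A,f^6B)$ with $f$ rational, and minimality would make $f$ constant. So for general $x$ the $2$-form descends to a nonzero form on the elliptic surface $y^2=w^3+A(x,t)w+B(x,t)$ over the $t$-line. The coefficients have degrees at most $8$ and $12$ in $t$, so this is an elliptic K3 surface. The period image thus has dimension at most $18$, and $\dim Z_2\le\dim P+38$.

It remains to exclude $\dim P\ge191$. In that case $a=9$ and the quotient has degree $1$, so two lines suffice in place of five. Then $\dim T\Sigma\ge171>s(8)$, whence $k\ge9$. The coefficients have degrees at most $4$ and $6$ in $t$, and the surface has no holomorphic $2$-form. This is a contradiction.
\end{proof}

\begin{prop}\label{double}
A very general $F\in Z$ has no $k$-extension with $k>d/3$ and $u_1\ne0$ whose zero locus carries $W$.
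\end{prop}

\begin{proof}
\emph{Step 1: the double solid.} Such an extension is $\Psi=F+u_1t+u_2t^2$ with $u_2\neq0$. Put $n=d-k$ and $G=u_1^2-4u_2F\in S_{2n}$. If the square of a prime $q$ divides $G$, then $q\mid u_1$ because $S/(F)$ is factorial, and so $q^2\mid u_2$. Dividing out increases $k$. Hence we may assume that $G$ is reduced. We have $n/2<k\le n\le39$.

The double solid $\mc D:y^2=G$ is birational to $\Psi=0$. It is regular, because $X$ is a nef and big divisor in the smooth locus of $\Psi=0$. The surface $X$ embeds in $\mc D$ by $y=u_1$, and
\[H^0(\mc D,\mo(X))=\CC\oplus S_k\cdot(y+u_1)/F .\]
So its small deformations in $\mc D$ are the surfaces $X_p=\{\Psi(x,p)=0\}$, $p\in S_k$. Let $Z_G$ be the $\GL_4$-invariant family swept out by the forms $G$. Then $\dim Z\le s(k)+\dim Z_G$. Since $\dim Z>\dim Y$,
\begin{equation}\label{budget}
\dim Z_G>2d^2+3-s(k).
\end{equation}
Let $Z_G'$ be a general fiber of the period map on $Z_G$, with tangent space $T_G$ of dimension $h$.

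\emph{Step 2: a sheaf of rank three.} Extend our $2$-form to a holomorphic form $\omega'$ on the family of double solids over $Z_G'$, odd in $y$. Its square is even, so it is pulled back from $Z_G'$. Contracting the square with a vertical vector shows that $\omega'$ is decomposable. Hence $dy\wedge\omega'$ is a regular decomposable $3$-form of weight $n$ on $\CC^4\times Z_G'$. Let $E'$ be the quotient of $T_G\otimes\mo$ by its kernel. As in Lemma \ref{elliptic}, $E'$ has rank $3$, positive slopes and degree at most $n$, and evaluation $T_G\otimes\mo\to\mo(2n)$ factors through it.

We claim that an element of $T_G$ vanishing as a polynomial on a general line vanishes there as a section of $E'$. The kernel of $E'\to\mo(2n)$ has rank $2$ and degree at most $-n$. If it had a section on a general line, then by Grauert-M\"ulich its reflexive hull would have a section $v\ne0$. Then $\iota_v\omega'$ would be a nonzero $1$-form on the smooth locus of $\mc D$. A singular curve of $\mc D$ lying on $X$ has the form $q=F=0$, where $q$ divides $u_1$ and $u_2$. At its general point $G$ has normal crossings, so the $1$-form extends to a resolution there. It therefore restricts to a holomorphic form on $X$, which is zero. The same holds for a general $X_p$, so $\iota_v\omega'=0$. This proves the claim.

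\emph{Step 3: a second variable.} Suppose that a very general $G$ has an $e$-extension $\Psi'=G+v_1t+\cdots$ such that $y^2=\Psi'$ carries $W$. A conic bundle over $\PP^3$ has no holomorphic $2$-form, so $e\le2n/3$.

We exclude $(n,e)=(29,19)$ and $(30,20)$. Here $\Psi'$ is cubic in $t$, and $v_3^2\Psi'=w^3+Aw+B$, where $w=v_3t+v_2/3$ and $(A,B)\in S_{40}\times S_{60}$. If $n=29$, the linear form $v_3$ divides the discriminant, and modulo $v_3$ the form $v_2/3$ is the multiple root. So in both cases $(A,B)$ leaves at most $s(e)$ parameters for $v_2$, and these data determine $G$ up to a scalar. Rescaling $(A,B)$ gives the same forms $G$. By Lemma \ref{elliptic}, $\dim Z_G\le s(e)+231$, which is $1771$ or $2002$. The right side of \eqref{budget} is at least $1771$ or $2005$ respectively, a contradiction. Hence $e\le e_n$, where
\[e_{29}=18,\qquad e_{30}=19,\qquad e_n=\lfloor2n/3\rfloor\ \text{ otherwise.}\]

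Let $\kappa\ge1$ be the largest integer such that a very general $W$ is carried by a surface $y^2=\Psi'(x_0,x_1,t)$, with $\Psi'$ a $\kappa$-extension of a reduced binary form of degree $2n$. Counting coefficients modulo scalars and translations of $t$, we get
\begin{equation}\label{rest}
\dim Z_G\le h+R_n(\kappa),\qquad R_n(\kappa):=\sum_{0\le i\le 2n/\kappa}(2n+1-i\kappa)-\kappa-2 .
\end{equation}
If $y^2=\Psi'$ carries $W$ over $\PP^3$ or over a plane, then so does its restriction to a general line, as the $2$-form is not pulled back from the base. Thus $e\le\kappa$. Moreover, no nonzero element of $T_G$ vanishes on $\kappa+1$ general planes. Otherwise the construction \eqref{limit}, applied to a curve in $Z_G'$, would give a $(\kappa+1)$-extension of $G|_H$. The limit threefold contains the constant double plane $y^2=G|_H$, on which $\omega'\ne0$, so it would carry $W$.

\emph{Step 4: a bound for $h$.} Let $a$ be the larger of $\lfloor n/2\rfloor$ and the top slope of $E'$. Put
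\[b=n-1-a,\qquad M=\tbinom{b+2}{2},\qquad \Pi=M(a+1)+\tbinom{a+1}{2},\qquad e=\min(a,\kappa,e_n).\]
We claim that
\begin{equation}\label{hbound}
h\le4+\min\big\{\phi_\kappa(a)+\phi_\kappa(b),\ s(b)+\max\{\Pi,\ s(e)+M(a-e)\}\big\}.
\end{equation}
The first bound follows from Lemma \ref{interp}(1) and convexity. If $a\le b+1$, then $\Pi\ge s(a)$ and the second bound is weaker. So let $a\ge b+2$, and let $P\subset S_a$ be the part of $T_G$ lying in the subsheaf $\mo(a)$. It has codimension at most $s(b)+4$.

No nonzero section of the quotient sheaf vanishes on $M$ general lines. To see this, specialize them to general lines through one point; the section then vanishes there to order $b+1$. By Step 2, fixing $G$ on $M$ general lines thus defines a subvariety whose tangent space $P_M$ lies in $P$, with codimension at most $M(a+1)$.

Suppose that $P_M=0$ or that the fixed part of $P_M$ moves with the lines. Then each further line adds a new fixed component. So $\dim P_M\le a+(a-1)+\dots+1$, and $\dim P\le\Pi$. Otherwise, let $e'$ be the degree of the moving part of $P_M$. General lines have maximal rank \cite{HH}, so $\dim P_M\le s(e')-M(e'+1)$ and $\dim P\le s(e')+M(a-e')$. Lemma \ref{rankone} gives an extension of $G$ of weight at least $e'$. The form $\omega'$ descends to it, because the fibers of $s\mapsto p_s(x)$ lie in its kernel. Step 3 gives $e'\le e$, and \eqref{hbound} follows by convexity in $e'$.

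\emph{Step 5: $\kappa\ge2$.} Let $h_1$ be the dimension of the space of elements of $T_G$ vanishing on a general plane $H$. We first show that
\begin{equation}\label{tauh}
\tau\le s(k-1)+h_1 .
\end{equation}
Let $g\in T$ vanish on $H$. The pull-back of $\omega'$ to $\mc X$ differs from $\omega$ by a form on $Z'$. By Lemma \ref{descent}, applied with $\xi\in H$, the covector $\iota_g\omega'$ kills $TX$ along $X\cap H$. Since $\omega'$ is decomposable and nonzero on $X$, this covector is zero there. Now $y\omega'$ is a polynomial form of weight $n<d$, so $g\in\ker\omega'$ on all of $H$. Thus $(\omega')^{\otimes2}|_H$ is constant when $F|_H$ is fixed. Its divisor modulo $2$ is $G|_H=0$, so after rescaling $G|_H$ is constant too. By Step 1, the deformations fixing both $G$ and $F|_H$ have dimension at most $s(k-1)$. This proves \eqref{tauh}.

The surface $\Psi|_H=0$ carries $W$, so $\tau\ge D(k)$ by Proposition \ref{antican}. Suppose $\kappa=1$. Then $h_1\le\binom{n-1}{2}+2$ by Lemma \ref{interp}(1), and also $h_1\le h/2$. The number $D(k)-s(k-1)-\binom{n-1}{2}-2$ increases with $n$. For $n=k$ it equals $6k(k-1)-s(k-1)-\binom{k-1}{2}$, which is positive for $3\le k\le28$. It is also positive for $(k,n)=(29,30)$. So $k=n=29$ and $h_1\ge379$. This forces the slopes $(27,1,1)$. Then \eqref{hbound} gives $h\le470$, contradicting $h_1\le h/2$.

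\emph{Step 6: conclusion.} We show that \eqref{rest} contradicts \eqref{budget}. The right side of \eqref{budget} is concave in $k$, so only the endpoints of the range $n/2<k\le\min(n,59-n)$ matter. For $n\le16$, the bound $h+R_n(\kappa)\le s(n-2)+(n+1)^2+4$ suffices; for $n=16$ it gives $973$, against $1033$.

For larger $n$, let $\Theta(n)$ be the maximum, over $\lfloor n/2\rfloor\le a\le n-2$ and $2\le\kappa\le2n/3$, of $R_n(\kappa)$ plus the right side of \eqref{hbound}. It is nondecreasing in $n$. Direct evaluation gives the following table, in which $\Theta$ and a maximizing pair $(a,\kappa)$ are taken at the top of each range.
\[
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & $(a,\kappa)$ & $\Theta$ & $\min\,(2d^2+3-s(k))$\\
\hline
$17$--$23$ & $(17,2)$ & $1082$ & $1135$\\
$24$--$28$ & $(18,18)$ & $1654$ & $1686$\\
$29$ & $(18,14)$ & $1739$ & $1771$\\
$30$ & $(19,14)$ & $1944$ & $2005$\\
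$31$--$32$ & $(21,21)$ & $2425$ & $2470$\\
$33$--$35$ & $(23,23)$ & $3089$ & $3311$\\
$36$--$39$ & $(26,26)$ & $4245$ & $4365$\\
\hline
\end{tabular}
\]
Every row contradicts \eqref{budget}.
\end{proof}

\subsection{Surfaces of degree $60$}

\begin{prop}\label{sixty}
The locus $\NL_{60}$ has infinitely many special components.
\end{prop}

\begin{proof}
For binary forms $A(x_0,x_1)$ and $B(x_0,x_1)$ of degrees $40$ and $60$, consider
\[\mc S_{A,B}=\{y^2+w^3+Aw+B=0\}\subset\PP(1,1,20,30).\]
We only use pairs for which this surface is quasi-smooth. Its primitive Hodge pieces are the parts of degrees $8$, $68$ and $128$ of the Jacobian ring $R$, and the differential of the period map is multiplication by $R_{60}$ \cite{Ste}. For $A=0$ and $B=x_0^{60}+x_1^{60}$ we have $R=\CC[x_0,x_1,w]/(x_0^{59},x_1^{59},w^2)$. Here $R_8R_{60}=R_{68}$, so a very general $\mc S_{A,B}$ has class group of rank one. Also, multiplication by $x_0^{34}x_1^{34}$ is injective on $R_8$. By Green's criterion \cite[Proposition 5.20]{Vbook}, the pairs for which $\mc S_{A,B}$ has Picard number at least $2$ are dense.

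For $f\in S_{30}$ and $g\in S_{20}$ put
\begin{equation}\label{example}
F=f^2+g^3+Ag+B .
\end{equation}
Fix $(A,B)$ and let $f,g$ be general. Then $X_F$ is smooth by generic smoothness, and $(x_0,x_1,g,f)$ defines a finite morphism $X_F\to\mc S_{A,B}$. The differential $(\dot f,\dot g)\mapsto2f\dot f+(3g^2+A)\dot g$ is injective, since $f$ and $3g^2+A$ are coprime and $\deg\dot g<\deg f$. So these $F$ form an irreducible family of dimension
\[s(30)+s(20)=7227>7202=2\cdot60^2+2 .\]
For a dense set of pairs $(A,B)$, this family therefore lies in a special component. If there were finitely many special components, every smooth surface \eqref{example} would lie in $\NL_{60}$.

We show that this is not so. Let $(A,B)$ be very general, and let $V\subset\PP(1,1,1,1,20,30)$ be the normal fourfold with the same equation as $\mc S_{A,B}$. Outside codimension $2$ it is a vector bundle over an open part of $\mc S_{A,B}$, so its class group has rank one. The system $|\mo_V(20)|$ is ample and base point free. By \cite{RS1}, its general member, the double solid $\mc D=\{w=g\}$, has the same class group. On $\mc D$, the sheaf $\mo(30)$ is very ample and $\omega_{\mc D}(30)=\mo(56)$ is globally generated. By \cite{RS2}, a very general member $X_F=\{y=f\}$ of $|\mo_{\mc D}(30)|$ again has the same class group. So $X_F$ has Picard number one.
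\end{proof}

\subsection{Proof of Theorem \ref{main}}
In view of Proposition \ref{sixty}, it remains to derive a contradiction from the assumption made in \S\S\ref{secW}--\ref{secdouble}. Let $d_1\ge d_2\ge\cdots$ be the slopes of $E$, and let $k$ be as in Proposition \ref{large}. We have $8\le d\le59$. Put $\nu=\max(4,\lceil17d/59\rceil)$, so that $4\nu-2>d$. For each integer $\mu\ge\nu$, Proposition \ref{sheaf} and Lemma \ref{interp}(1), (2), (4) give an $r\le3$ such that
\begin{equation}\label{cap}
\tau\le N_1+\dots+N_r+\sum_{i>r}s(d_i-1),\qquad d_{r+1}\le\mu,\qquad r\mu+\sum_{i>r}d_i\le d .
\end{equation}

\emph{Case 1: $N_i\le s(\nu-1)+(3-i)(d+1)$ for $i=1,2,3$.} Take $\mu=\nu$ in \eqref{cap}. For $d\le55$ we get
\[\tau\le d(\nu+1)(\nu+2)/6+3d+3<d^2+2d-6 .\]
For $56\le d\le59$ we have $\nu=17$, and $\tau\le3s(16)+s(7)+180=3207<3242\le d^2+2d-6$. Both contradict Proposition \ref{large}.

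\emph{Case 2: $N_1>N_2+d+1$.} Apply Lemma \ref{rankone} to the subvariety with tangent space $T(\Xi)$, where $|\Xi|=N_2$. With Lemma \ref{interp}(5), we obtain a $k_1$-extension $\Psi$ of $F$ such that $N_1\le s(k_1)$. The form $\eta$ descends to the total space of $\mo(k_1)$, so its residue descends to $\Psi=0$. This threefold and its restriction over a general plane therefore carry $W$. Proposition \ref{double} gives $k_1\le d/3$. By Case 1 we have $k_1\ge\nu$. Taking $\mu=k_1+1$ in \eqref{cap}, and using $4\le k_1\le19$ and $d\ge3k_1$, we get
\[\tau\le d(k_1+2)(k_1+3)/6<d^2+\tfrac43d(k_1-3)<D(k_1).\]
This contradicts Proposition \ref{antican}(2).

From now on $N_1\le N_2+d+1$. Since Case 1 does not occur, one of the next two cases holds. In each we find integers $e_1\ge e_2\ge\dots\ge0$ such that
\begin{equation}\label{profile}
e_1\le\tfrac{25}{59}d,\qquad e_1+e_2\le\tfrac{42}{59}d,\qquad e_1+e_2+e_3\le\tfrac{58}{59}d,\qquad\sum e_i\le d,
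\end{equation}
\begin{equation}\label{final}
\tau\le\sum\psi_k(e_i)+s(\nu-1-k)+s(d-3\nu-k).
\end{equation}
At least four of the $e_i$ will be positive, so the third inequality in \eqref{profile} follows from the fourth.

\emph{Case 3: $N_3>s(\nu-1)$.} Take $e_i=d_i$. Then \eqref{final} holds by Lemma \ref{interp}(1). If $d_1-d_2\ge2$ or $d_2-d_3\ge2$, Lemma \ref{interp}(3) gives $d_2\ge\nu$ and $d_3\ge\nu-1$. So $d_1\le d-2\nu$ and $d_1+d_2\le d-\nu$. Otherwise $d_1\le(d+2)/3$ and $d_1+d_2\le(2d+1)/3$. Either way \eqref{profile} holds.

\emph{Case 4: $N_3\le s(\nu-1)<N_2$ and $N_2>N_3+d+1$.} Let $a_1\ge a_2$ be the slopes of the sheaf generated by the space $V_2$ of Lemma \ref{interp}(5), and put $c=a_1+a_2$. By Lemma \ref{interp}(3), either $a_1\le a_2+1$ or $N_2\le s(a_2)$. In both cases
\[a_1\ge\nu,\qquad a_2\ge\nu-1,\qquad N_1+N_2\le2s(c/2)+d+1 ,\]
where $s$ is evaluated as a polynomial.

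Suppose $c>7d/10$. By Proposition \ref{ranktwo},
\[\dim Z\le2s(c/2)+s(d-c)+20(d-c)+3d+1 .\]
The right side is convex in $c$. For fixed $c/d$, its quotient by $d^2$ is convex in $d$. At $c/d=7/10$ and $5/6$, it is less than $122$ and $107$ when $d=8$, and less than $5669$ and $6902$ when $d=59$. So $\dim Z<2d^2$, contradicting \eqref{special}.

Hence $c\le7d/10$, and $a_1\le\max(7d/10-\nu,\,7d/20+1/2)\le25d/59$. The quotient of $E$ by the saturated rank two subsheaf has degree at most $d-c$ and at least two positive slopes. Apply Lemma \ref{interp}(4) to it with $\mu=\nu$, and use $N_3\le s(\nu-1)$. Its contribution to $\tau$ is at most $\sum s(b_i-1)$, where $b_i\le\nu$, $\sum b_i\le d-c$, and at least two $b_i$ are positive. The contribution of $V_2$ is at most $\psi_k(a_1)+\psi_k(a_2)$. Let the $e_i$ be the $a_i$ and $b_i$ in decreasing order. Since $a_1+b_i\le d-1-a_2\le d-\nu$, we get \eqref{profile}. Since $\sum b_i\le d-2\nu+1$, we get \eqref{final}.

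\emph{End of the proof.} Extend the functions $\psi_k(a)$ and $s(a-k)$ to real $a\ge0$ by linear interpolation. They are convex and nondecreasing. As $k\ge4$, their quotients by $a^2$ are nondecreasing on the positive integers. So with $\lambda=59/d$, each of these functions $f$ satisfies $\lambda^2f(a)\le f(\lambda a)$ at integers $a$. Also $D(k)/d^2$ decreases in $d$ for $d\ge2k$. Multiply \eqref{final} by $\lambda^2$, and use \eqref{profile}, convexity and $\tau\ge D(k)$. We obtain
\begin{align*}
3483+2(k-3)(59-k)&\le\psi_k(25)+\psi_k(17)+\psi_k(16)+1+s(17-k)+s(8-k)\\
&\le4717-s(24-k).
\end{align*}
This says that $s(24-k)+2(k-3)(59-k)\le1234$. It fails for every $k$ with $4\le k\le29$: the least value of the left side is $1276$, attained at $k=14$ and $k=15$. This contradiction proves the theorem.\qed

\begin{rem}
The proof gives no bound for the number of special components when $d\le59$, since Lemma \ref{lemW} is not effective. It also leaves open the determination of all degrees $d>60$ in which the conjecture fails.
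\end{rem}

\end{document}
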